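# Linear and asymptotically sharp regularity bounds for projective toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the coordinate ring of a nondegenerate projective toric variety, not necessarily normal, of dimension $d$, codimension $c$ and degree $e$. The toric Eisenbud–Goto conjecture predicts $\operatorname{reg}R\le e-c$. We prove
$$\operatorname{reg}R\le (d+1)\min\{e-1,\ 8(e-c)\}$$
over every field. In each fixed codimension we prove that all syzygies have degree at most $(1+o(1))e$, which is the conjectured leading term. The main tool is a sharp exchange theorem for nonnegative integer solutions of linear equations, derived from the Chow form and Hall's marriage theorem.

## 1. Introduction

Tchernev and Varisco [TV] showed that the minimal free resolution of a toric ring is determined by its Betti category, whose objects are the multidegrees of the syzygies. This leaves the question of how large these degrees can be. In the standard graded case the expected answer is the Eisenbud–Goto bound.

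Let $L\subset\mathbb Z^n$ be a lattice of rank $c$. We always assume that $L$ is *homogeneous*: its vectors have coordinate sum zero. For a field $\Bbbk$, put
$$S=\Bbbk[y_1,\dots,y_n],\qquad I_L=(y^u-y^v: u-v\in L),\qquad R=S/I_L .$$
Then $X=\operatorname{Proj}R$ has codimension $c$ and dimension $d=n-c-1$. Write $e=e(L)$ for its degree. If $L$ is saturated, $X$ is a *projective toric variety*. It is *nondegenerate* if $I_L$ contains no linear form.

Eisenbud and Goto [EG] conjectured that $\operatorname{reg}R\le e-c$ for every nondegenerate projective variety. McCullough and Peeva [MP] showed that in general no polynomial in $e$ bounds the regularity. The toric case is open.

**Previous results.**

* The conjecture holds for Cohen–Macaulay rings [EG], for curves [GLP], and for toric varieties of codimension two [PS].
* It holds for several classes of simplicial toric rings [HH, N, GGG]. Hoa and Stückrad [HS] proved it for all simplicial toric rings up to a factor of the dimension or codimension.
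* For general toric varieties, Sturmfels's bound is $\operatorname{reg}I_L\le nce/2$; see [Stu] and [PS, (7.2)]. In fixed dimension this bound can have order $e^3$.
* In terms of $e$ alone, Caviglia and Hilmer [CH] recently obtained $\operatorname{reg}I_L\le e^e(e-1)$.

**New results.** All statements hold over every field.

**Theorem A.** *If $e\ge2$, then $\operatorname{reg}R\le(d+1)(e-1)$. If moreover $X$ is a nondegenerate toric variety, then*
$$\operatorname{reg}R\le 8(d+1)(e-c)\qquad\text{and}\qquad \operatorname{reg}I_L<2e^2 .$$

The first bound has the same form as Mumford's bound for smooth complex varieties [BM], but allows arbitrary toric singularities.

**Theorem B.** *For all $c\geq1$ and $\varepsilon>0$ there is an $e_0$ with the following property. If $L$ has rank $c$ and degree $e\ge e_0$, then*
$$\operatorname{Tor}^S_i(R,\Bbbk)_j=0\quad\text{for all $i$ and all } j\ge(1+\varepsilon)e .$$
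*In particular $\operatorname{reg}I_L<(1+\varepsilon)e$. The number $e_0$ is independent of $n$, $d$ and $\Bbbk$.*

The leading constant $1$ is optimal for every $c$: the monomial curve with exponents $0,1,\dots,c-1,e-1,e$ has $\operatorname{reg}R=e-c$. We do not prove the exact inequality $\operatorname{reg}R\le e-c$, and our proof gives no explicit $e_0$.

**Corollary C.** *Let $\mathcal A\subset\mathbb Z^d$ be finite, with $\mathcal A-\mathcal A$ generating $\mathbb Z^d$. Put $P=\operatorname{conv}\mathcal A$, and suppose $e=d!\operatorname{Vol}(P)\ge2$. For all $m>(d+1)(e-2)$, the $m$-fold sumset $m\mathcal A$ satisfies the following.*

1. *Its size $|m\mathcal A|$ is given by Khovanskii's polynomial.*
2. *A lattice point $b\in mP$ lies in $m\mathcal A$ if and only if, for every vertex $v$ of $P$, the point $b-mv$ lies in the monoid generated by $\mathcal A-v$.*

In terms of $e$, the thresholds of Granville, Smith and Walker [GSmW] are about $|\mathcal A|^2e$ for (1) and $(d+1)(\#\text{vertices}-d)e^2$ for (2). They suggest that $e$ suffices for (2). A threshold of about $(d+1)e$ was known when $P$ is a simplex [CG, GShW].

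These results rest on the following statement. Write $L_{\mathbb R}$ for the real span of $L$.

**Theorem D (exchange theorem).** *Let $u\in\mathbb N^n$ and $x\in\mathbb R^n_{\ge0}$ satisfy $x-u\in L_{\mathbb R}$. If $x_o>u_o+e-1$ for some index $o$, then there is a $v\in\mathbb N^n$ with $v-u\in L$ and*
$$u_o<v_o\le u_o+e .$$

Both constants are sharp for $L=\mathbb Z(e,-e)$.

Equations obtained from Chow forms are classical; Kollár [K] used them for the effective Nullstellensatz. Merging coordinates, as in Section 2, goes back to the reduction to curves in [PS].

## 2. The degree of a lattice

Let $\Gamma=\mathbb Z^n/L$, and let $m$ be the order of its torsion subgroup. Let $A=(a_1\cdots a_n)$ be the matrix of the map $\mathbb Z^n\to\Gamma/\text{torsion}\cong\mathbb Z^{d+1}$. The points $a_i$ lie in an affine hyperplane, and $P=\operatorname{conv}(a_i)$ has dimension $d$. A toric variety is nondegenerate exactly when the $a_i$ are distinct.

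For $\sigma\subset[n]$ of size $d+1$, put $\operatorname{vol}\sigma=m|\det A_\sigma|$. This is also the absolute value of the complementary $c\times c$ minor of a basis matrix of $L$. For every triangulation of $P$ with vertices among the $a_i$,
$$e=\sum_\sigma\operatorname{vol}\sigma ,$$
where the sum runs over the maximal simplices.

Let $G_L=\{\xi\in(\mathbb C^*)^n:\xi^z=1\text{ for all }z\in L\}$. The closure $X_L$ of its image in $\mathbb P^{n-1}_{\mathbb C}$ has degree $e$. It is a union of $m$ torus translates of the toric variety of $A$.

For $J\subset[n]$, the *restriction* of $L$ is $L\cap\mathbb Z^J$. To *merge* a set of coordinates is to replace them by their sum and take the image of $L$.

**Lemma 2.1.** *Every maximal minor of a basis matrix of $L$ has absolute value at most $e$. Neither restriction nor merging increases the degree.*

*Proof.* The first statement holds because every simplex on the $a_i$ lies in $P$.

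The group $G_{L\cap\mathbb Z^J}$ is the coordinate projection of $G_L$, and linear projection does not increase degree.

If $L'$ is obtained by merging, then $G_{L'}$ is the intersection of $G_L$ with the linear space on which the merged coordinates agree. So $X_{L'}$ is a union of irreducible components of a linear section of $X_L$. Apply the refined Bézout inequality [F, Example 12.3.1]. ∎

We write $\mathbf 1_F$ for the indicator vector of $F$, and $z(F)=\sum_{i\in F}z_i$.

## 3. The exchange theorem

Fix $\omega\in\mathbb R^n$ with coordinates linearly independent over $\mathbb Q$. If $(a_j)_{j\in\sigma}$ is a basis of $\mathbb R^{d+1}$, let $(\lambda^\sigma_j)_{j\in\sigma}$ be the dual basis, and put
$$s_\sigma(i)=\omega_i-\sum_{j\in\sigma}\lambda_j^\sigma(a_i)\,\omega_j .$$
The maximal simplices of the regular triangulation defined by $\omega$ form the set
$$\mathcal T=\{\sigma: s_\sigma(i)>0\text{ for all }i\notin\sigma\}.$$

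The Chow form $\operatorname{Ch}(\Lambda)$ of $X_L$ is a form of degree $e$ in the maximal minors $[\sigma]$ of a $(d+1)\times n$ matrix $\Lambda$. It vanishes whenever $\mathbb P(\ker\Lambda)$ meets $X_L$. Give $[\sigma]$ the weight $\omega(\sigma)$. By the theorem of Kapranov, Sturmfels and Zelevinsky ([KSZ]; [GKZ, Chapter 8, §3]), up to a nonzero scalar,
$$\operatorname{Ch}=\prod_{\sigma\in\mathcal T}[\sigma]^{\operatorname{vol}\sigma}+(\text{bracket monomials of strictly greater weight}).\tag{3.1}$$

The cited theorem concerns saturated lattices with distinct $a_i$, and the general case follows at once. With repeated points, one sums the corresponding columns of $\Lambda$, and the lowest term uses only the copies of least weight. With torsion, one multiplies the Chow forms of the $m$ translates.

**Proposition 3.1.** *Let $q=\sum_{\sigma\in\mathcal T}q^\sigma$, where $q^\sigma\in\mathbb N^n$ vanishes on $\sigma$ and has coordinate sum $\operatorname{vol}\sigma$. Then there is a $q'\in\mathbb N^n$ with $q'-q\in L$ and $\omega\cdot q'<\omega\cdot q$.*

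*Proof.* Let $M$ be the $(d+2)\times n$ matrix with columns $(a_i,\omega_i)$. For each $(d+1)$-set $\sigma$ define the linear form $\ell_\sigma(y)=\det(M_\sigma\mid My)$. For $\sigma\in\mathcal T$,
$$\ell_\sigma(y)=\det(A_\sigma)\sum_{i\notin\sigma}s_\sigma(i)\,y_i .\tag{3.2}$$

Substitute $[\sigma]\mapsto\ell_\sigma(y)$ in the part of (3.1) of weight $\mu$, and call the result $\sum_p g_{\mu,p}y^p$. For the least weight $\mu_0$, this polynomial is $\prod_{\mathcal T}\ell_\sigma^{\operatorname{vol}\sigma}$. All the numbers $s_\sigma(i)$ in (3.2) are positive, so no cancellation occurs in the product. Hence $g_{\mu_0,q}\ne0$.

Let $t>0$, $D=\operatorname{diag}(t^{\omega_i})$ and $\xi\in G_L$. Consider the numbers
$$t^{\omega(\sigma)}\ell_\sigma(D\xi)=\det\big((MD)_\sigma\mid MD\xi\big).$$
If $MD\xi=0$, they all vanish. Otherwise they are the maximal minors of $\pi MD$, for a suitable linear map $\pi:\mathbb C^{d+2}\to\mathbb C^{d+1}$ with kernel spanned by $MD\xi$. That matrix kills $\xi$. In either case $\operatorname{Ch}$ vanishes at these numbers, so
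$$\sum_{\mu,p}g_{\mu,p}\,t^{\mu+\omega\cdot p}\,\xi^p=0\qquad\text{on }\mathbb R_{>0}\times G_L .$$

Distinct characters are linearly independent. So there is a pair $(\mu,q')\ne(\mu_0,q)$ with $g_{\mu,q'}\neq0$, $q'-q\in L$ and $\mu+\omega\cdot q'=\mu_0+\omega\cdot q$. If $\mu=\mu_0$, the independence of the $\omega_i$ forces $q'=q$. Thus $\mu>\mu_0$, and $\omega\cdot q'<\omega\cdot q$. ∎

*Proof of Theorem D.* After subtracting $u_o\mathbf 1_{\{o\}}$ from $u$ and $x$, we may assume $u_o=0$.

Choose $\omega$ with $\omega_o$ sufficiently negative relative to the other coordinates. The inequalities defining $\mathcal T$ then show that every $\sigma\in\mathcal T$ contains $o$, and that $\lambda^\sigma_o(a_i)\ge0$ for all $i$. So the simplices $\sigma\setminus\{o\}$ lie in the boundary of $P$. The pyramids over them with a common apex $a_i$ lie in $P$ and have disjoint interiors. Therefore
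$$\sum_{\sigma\in\mathcal T}\operatorname{vol}(\sigma)\,\lambda^\sigma_o(a_i)\le e\qquad\text{for every }i.\tag{3.3}$$

Replace $u$ by the vector of least weight among those in $\mathbb N^n\cap(u+L)$ with $o$-coordinate zero. Form a bipartite graph with $\operatorname{vol}\sigma$ copies of each $\sigma\in\mathcal T$ on the left and $u_i$ copies of each $i$ on the right. Join $\sigma$ to $i$ when $i\notin\sigma$.

Suppose that a matching covers the left side. It gives a vector $q\le u$ as in Proposition 3.1. The vector $v=u-q+q'$ has smaller weight than $u$, so $v_o>0$. Also $v_o=q'_o\le e$, since $q'$ has coordinate sum $e$. This is the required $v$.

Suppose that no such matching exists. By Hall's theorem there is a nonempty $\mathcal S\subset\mathcal T$ such that
$$u([n]\setminus\tau)\le \nu-1,\qquad\text{where }\tau=\bigcap_{\sigma\in\mathcal S}\sigma,\quad \nu=\sum_{\sigma\in\mathcal S}\operatorname{vol}\sigma\le e .$$
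Put $W=\sum_{\sigma\in\mathcal S}\operatorname{vol}(\sigma)\lambda_o^\sigma$. Then $W(a_o)=\nu$, and $W(a_i)=0$ for $i\in\tau\setminus\{o\}$. By (3.3), $0\le W(a_i)\le e$ for all $i$. Hence
$$\nu x_o\le W(Ax)=W(Au)\le e(\nu-1).$$
This gives $x_o\le e-e/\nu\le e-1$, contrary to the hypothesis. ∎

We will also need a version in which only some coordinates are constrained.

**Corollary 3.2.** *Let $Z,J,O\subset[n]$ be disjoint. Let $z\in\mathbb Z^n$ and $x\in z+L_{\mathbb R}$ satisfy*
$$x_Z=z_Z,\qquad z_J\ge0,\qquad x_J\ge0,\qquad x(O)>z(O)+e-1 .$$
*Then some $z'\in z+L$ satisfies $z'_Z=z_Z$, $z'_J\ge0$ and $z(O)<z'(O)\le z(O)+e$.*

*Proof.* Restrict $L$ to $[n]\setminus Z$ and merge $O$ into one coordinate. The degree stays at most $e$. Add the same large integer to all coordinates of $z$ and $x$ outside $J$. Apply Theorem D and lift the resulting lattice vector. ∎

## 4. Vanishing of local cohomology

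Let $N\ge1$ be an integer. Say that $L$ has *threshold $N$* if the following holds for every index $o$:

> If $u\in\mathbb N^n$ has $u_o=0$, and some nonnegative $x\in u+L_{\mathbb R}$ has $x_o>N$, then some $v\in\mathbb N^n\cap(u+L)$ has $v_o>0$.

By Theorem D, a lattice of degree $e\ge2$ has threshold $e-1$.

Fix $\alpha\in\Gamma$, with image $\bar\alpha\in\mathbb Z^{d+1}$. Put $\operatorname{neg}(x)=\{i:x_i<0\}$ and
$$\mathcal U=\{F\subset[n]:\operatorname{neg}(z)\subset F\text{ for some }z\in\mathbb Z^n\text{ of class }\alpha\}.$$
The degree-$\alpha$ part of the Čech complex of $R$ on $y_1,\dots,y_n$ has one basis vector for each $F\in\mathcal U$. Its differential adds one element to $F$, with the usual signs.

**Lemma 4.1.** *Let $L$ have threshold $N$. Suppose that $x\in\mathbb R^n$ satisfies $Ax=\bar\alpha$, $\operatorname{neg}(x)\subset F$ and $x_o>N-1$, where $o\notin F$. If $F\cup\{o\}\in\mathcal U$, then $F\in\mathcal U$.*

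*Proof.* Suppose $F\notin\mathcal U$. Every integer vector $z$ of class $\alpha$ with $\operatorname{neg}(z)\subset F\cup\{o\}$ then has $z_o\le-1$. Choose one with $z_o$ maximal.

Add $M\mathbf 1_F-z_o\mathbf 1_{\{o\}}$ to both $z$ and $x$, where $M$ is a large integer. The resulting vectors are nonnegative, with $o$-coordinates $0$ and greater than $N$ respectively. Apply the threshold property and subtract the same vector again. The result contradicts the maximality of $z_o$. ∎

**Proposition 4.2.** *If $L$ has threshold $N$, then $H^i_{\mathfrak m}(R)_\alpha=0$ for all $i$ whenever $\deg\alpha>(d+1)(N-1)$. Consequently $\operatorname{reg}R\le(d+1)N$.*

*Proof.* Let $\mathcal X$ be the finite set of real solutions of $Ax=\bar\alpha$ for which the $a_i$ with $x_i\ne0$ are linearly independent. Distinct members of $\mathcal X$ have distinct supports. So we can choose $\beta_i>0$ such that $f(x)=\sum\beta_i|x_i|$ is injective on $\mathcal X$.

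For $F\in\mathcal U$, the polyhedron
$$K_F=\{x:Ax=\bar\alpha,\ \operatorname{neg}(x)\subset F\}$$
is nonempty. On its intersection with any orthant, $f$ is linear, and the vertices belong to $\mathcal X$. Hence exactly one point $x(F)\in\mathcal X$ minimizes $f$ on $K_F$.

If $F\subset F'$, then $f(x(F'))\le f(x(F))$. So the values $f(x(F))$ filter the Čech complex by subcomplexes. The successive quotients have the bases
$$\mathcal U_x=\{F\in\mathcal U:x(F)=x\},\qquad x\in\mathcal X .$$

Fix $x\in\mathcal X$. It has at most $d+1$ nonzero coordinates, and their sum is $\deg\alpha$. So $x_o>N-1\ge0$ for some $o$. We claim that for $o\notin F$,
$$F\in\mathcal U_x\iff F\cup\{o\}\in\mathcal U_x .$$

Let $F\in\mathcal U_x$. Since $x_o>0$, the polyhedra $K_F$ and $K_{F\cup\{o\}}$ agree near $x$. By convexity, $x$ also minimizes $f$ on $K_{F\cup\{o\}}$. Conversely, let $F\cup\{o\}\in\mathcal U_x$. Then $x\in K_F\subset K_{F\cup\{o\}}$, and $F\in\mathcal U$ by Lemma 4.1. This proves the claim.

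Each quotient is therefore the mapping cone of an isomorphism, so it is exact. The regularity bound follows because $H^i_{\mathfrak m}(R)=0$ for $i>d+1$. ∎

Taking $N=e-1$ proves the first bound of Theorem A.

*Proof of Corollary C.* Take the $a_i$ to be the points of $\mathcal A\times\{1\}$. Then $|m\mathcal A|=\dim R_m$. Part (1) follows from Proposition 4.2, since the Hilbert function and Hilbert polynomial differ by the Euler characteristic of local cohomology.

In (2), necessity is clear. For sufficiency put $\alpha=(b,m)$. The condition says that $\{o\}\in\mathcal U$ for every vertex $a_o$. By Carathéodory's theorem, $\alpha=Ax$ with $x\ge0$ supported on at most $d+1$ vertices. Some $x_o$ exceeds $e-2$, and Lemma 4.1 gives $\emptyset\in\mathcal U$. ∎

## 5. The remaining bounds of Theorem A

In this section $L$ is saturated, the $a_i$ are distinct, and $e\ge2$. Put $\gamma=e-c\ge1$.

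### The bound in terms of $e-c$

By Proposition 4.2, the following statement suffices.

**Proposition 5.1.** *The lattice $L$ has threshold $8\gamma$.*

*Proof.* Let $1+h_1^*t+\dots+h_s^*t^s$, with $h^*_s\ne0$, be the Ehrhart $h^*$-polynomial of $P$. Its coefficients are nonnegative and sum to $e$. Also $h_1^*\ge c$, because $P$ has $h_1^*+d+1$ lattice points. We use three known results.

* If $s\ge3$, Stanley's inequality $1+h_1^*\le h_{s-1}^*+h_s^*$ [Sta] gives $e\ge2(c+1)$. Hence $e\le2\gamma$.
* If $s=2$, Treutlein's theorem [T] says that $h_1^*\le3h_2^*+3$ or $(h_1^*,h_2^*)=(7,1)$. Hence $e-1\le4(h_2^*+1)\le4\gamma$.
* If $s=1$, then by Batyrev and Nill [BN] either $P$ is an exceptional simplex, with $e=4$, or $P$ is a Lawrence prism.

Theorem D therefore settles every case except that of Lawrence prisms.

For a Lawrence prism we can choose coordinates in which $P$ is the convex hull of the segments $[0,l_j]\times\{\mathbf 1_{\{j\}}\}\subset\mathbb R\times\mathbb R^d$, for $1\le j\le d$. Here $\sum l_j=e$. Exactly $g=\gamma-1$ lattice points of these segments are missing from $A$, and no endpoint is missing.

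Let $u,x,o$ be as in the definition of threshold, with $x_o>8\gamma$. Let $a$ be the position of $a_o$ on its segment. View $u$ as a collection of tokens on the segments. More than $8\gamma$ tokens lie on the segment of $a_o$, and none is at $a$. After reflecting all segments if necessary, at least $3\gamma$ of them lie below $a$. In particular $a\ge1$.

Reserve $3\gamma$ such tokens, and let $\delta_1,\dots,\delta_{3\gamma}\in[1,a]$ be their distances from $a$. Since $Au=Ax$, the positions of all tokens sum to more than $8\gamma a$. So the positions of the unreserved tokens sum to more than $5\gamma a$.

It suffices to lower unreserved tokens by a total equal to a nonempty subsum of the $\delta_i$. We can then raise the corresponding reserved tokens to $a$. A token at position $p$ can be lowered by any integer in $[0,p]$ with at most $g$ exceptions, and neither $0$ nor $p$ is an exception.

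Suppose first that at least $a$ unreserved tokens have positions in $[1,3\gamma]$. We use a classical fact: any $k$ integers in $[1,l]$ and any $l$ integers in $[1,k]$ have equal nonempty subsums. To see this, assume by symmetry that the first total is at most the second. Each of the $k+1$ partial sums of the first list is at distance between $0$ and $k-1$ from the least partial sum of the second list that is not smaller. Two of these distances agree, which proves the fact. Apply it with $k=3\gamma$ and $l=a$, and lower the selected tokens to $0$.

Otherwise, the unreserved tokens at positions greater than $3\gamma$ have total position $T>2\gamma a$. If there is only one such token, then one of the $g+1$ sums $\delta_1+\dots+\delta_k$, for $1\le k\le\gamma$, is an allowed lowering.

If there are at least two, every total in $[2g,T-2g]$ can be achieved. For two tokens, each such total has at least $2g+1$ splittings, of which at most $2g$ are excluded. The resulting interval contains at least $g+1$ integers, so each further token extends it without gaps. Finally, $T>\max(6\gamma,2\gamma a)\ge4g+a$. So the first partial sum of the $\delta_i$ exceeding $2g$ lies in this interval. ∎

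### The bound in terms of $e$ alone

Let $\operatorname{supp}L$ be the set of coordinates that do not vanish identically on $L$. Deleting the other coordinates changes neither the degree nor the regularity.

**Lemma 5.2.** $|\operatorname{supp}L|\le2e$.

*Proof.* Assume $\operatorname{supp}L=[n]$, and use induction on $c\geq1$. Let $a_o$ be a vertex of $P$. Let $L'$ be the restriction to $[n]\setminus\{o\}$, of degree $e'$. The remaining points span a strictly smaller polytope of the same dimension, so $e'<e$. Applied to $L'$, this argument shows that $e'\ge2$ if $L'\ne0$.

Write $L=L'\oplus\mathbb Zz$ and $C=[n]\setminus\operatorname{supp}L'$. Then $z_i\ne0$ for $i\in C$. Choose the sign of $z$ so that $C^+=\{i\in C:z_i>0\}$ contains at least half of $C$, and put $r=z(C^+)\ge|C|/2$.

Merge $C^+$. The new row of the basis matrix is $(0,\dots,0,r)$. A triangulation of the other points therefore has total volume $re'$, so $re'\le e$ by Lemma 2.1.

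If $L'=0$, then $n\le2r\le2e$. Otherwise $n\le2(e'+r)$ by induction. We have $e'+r\le e$: use $e'<e$ when $r=1$, and $e'+r\le re'$ when $r\ge2$. ∎

We may thus assume $d+1\le2e-1$. Then $\operatorname{reg}I_L\le(2e-1)(e-1)+1<2e^2$. This completes the proof of Theorem A.

## 6. Proof of Theorem B

For $\alpha\in\Gamma$, let $\mathcal F$ be the set of vectors in $\mathbb N^n$ of class $\alpha$. Let $\Delta$ be the simplicial complex generated by their supports. The Koszul complex gives [MS, Theorem 9.2]
$$\operatorname{Tor}_i^S(R,\Bbbk)_\alpha\cong\widetilde H_{i-1}(\Delta;\Bbbk).$$

Suppose that Theorem B fails. Then there is a sequence of pairs $(L,\alpha)$, with $L$ of bounded rank, such that
$$h:=\deg\alpha\to\infty,\qquad h\ge(1+\varepsilon)e,\qquad \Delta\text{ is nonempty and not contractible}.\tag{6.1}$$
Restrict $L$ to the coordinates that are positive somewhere on $\mathcal F$. This preserves (6.1), by Lemma 2.1. We may assume that the rank $c$ is constant. It is positive, since $\Delta$ is not a simplex.

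We pass to subsequences freely. The symbols $O$, $o$, $\gtrsim$ and $\asymp$ refer to the sequence, and estimates are uniform in the coordinate index $i$. The number $n$ may be unbounded.

Steps 1–3 show that the real fiber is nearly one-dimensional modulo bounded lattice vectors. Steps 4 and 5 use the exchange theorem along that one direction.

### Step 1. Two norms and a volume inequality

Put $V=L_{\mathbb R}$, $K=(\mathcal F+V)\cap\mathbb R^n_{\ge0}$ and $w_i=\max_{z\in K}z_i\ge1$. The polytope $K$ has dimension $c$. Every coordinate has minimum $0$ on $K$, because $\Delta$ is not a cone. The centroid $\bar z$ of $K$ satisfies $\bar z_i\ge w_i/(c+1)$, so $\sum w_i\asymp h$.

By John's theorem, $V$ has a Euclidean norm with
$$|z|\asymp\max_i|z_i|/w_i .$$
In this norm $K$ has diameter $O(1)$ and contains a ball of radius $\asymp1$ about $\bar z$. The functional $z\mapsto z_i$ has norm $\asymp w_i$.

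Apply John's theorem also to $\|z\|_1=\sum|z_i|$, and diagonalize. We obtain an orthonormal basis $f_1,\dots,f_c$ of $V$ and numbers $s_1\le\dots\le s_c$ with
$$\Big\|\sum t_jf_j\Big\|_1\asymp\sum s_j|t_j| .$$
Here $s_1\gtrsim1$, and $s_c\asymp\sum_j\|f_j\|_1\asymp\sum_iw_i\asymp h$. Put $s_0=1$.

Choose independent vectors $v_1,\dots,v_c\in L$ realizing the successive minima of $|\cdot|$, in order of decreasing length. Write $|v_j|=1/\mu_j$, so that $\mu_1\le\dots\le\mu_c$. We claim that
$$\prod_{j=1}^c s_j/\mu_j=O(e).\tag{6.2}$$

The unit ball dual to $\|\cdot\|_1$ on $V$ is the convex hull of the functionals $\sum\pm z_i$. By multilinearity, some $c$ of them have determinant $\gtrsim\prod s_j$ in absolute value on the basis $(f_j)$. By Minkowski's second theorem, their determinant on a basis of $L$ is $\gtrsim\prod s_j/\mu_j$.

Merge the coordinates according to their signs in these $c$ functionals. At most $2^c$ coordinates remain, and the rank is still $c$. By Lemma 2.1 and the Cauchy–Binet formula, the determinant is $O(e)$. This proves (6.2).

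### Step 2. The two sets of scales interlock

Put $E_j=\operatorname{span}(f_1,\dots,f_j)$ and $V_j=\operatorname{span}(v_{j+1},\dots,v_c)$.

Suppose that $0\le j\le j'<c$ and $s_j=o(\mu_{j'+1})$. If $i\in\operatorname{supp}V_{j'}$, then some $v_l$ with $l>j'$ has a nonzero integer $i$-th coordinate. So $w_i\gtrsim\mu_{j'+1}$. Hence
$$|z_i|/w_i=o(|z|)\qquad(z\in E_j,\ i\in\operatorname{supp}V_{j'}).\tag{6.3}$$
For $z'\in V_{j'}$, the norm $|z'|$ is comparable to the maximum of $|z'_i|/w_i$ over these same coordinates. So $|z'|=O(|z+z'|)+o(|z|)$, and therefore
$$|z|+|z'|=O(|z+z'|)\qquad(z\in E_j,\ z'\in V_{j'}).\tag{6.4}$$

We claim that $\mu_{j+1}=O(s_j)$ for $0\le j<c$. If not, pass to a subsequence with $s_j=o(\mu_{j+1})$. Then $V=E_j\oplus V_j$, with bounded projections by (6.4).

For $p\in\mathcal F$, write $\bar z-p=z+z'$ in this decomposition. Round $z'$ to an integer combination $v$ of $v_{j+1},\dots,v_c$. The rounding error has norm $O(1/\mu_{j+1})=o(1)$. By (6.3),
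$$(p+v)_i=\bar z_i+o(w_i)>0\qquad(i\in\operatorname{supp}V_j),$$
and the other coordinates of $p$ are unchanged. So every facet of $\Delta$ contains $\operatorname{supp}V_j$. Then $\Delta$ is a cone, a contradiction. The claim follows.

Since $s_c\asymp h\ge e$, inequality (6.2) gives $\prod_{j=0}^{c-1}s_j/\mu_{j+1}=O(1)$. Every factor is bounded below, so
$$\mu_{j+1}\asymp s_j\qquad(0\le j<c).\tag{6.5}$$

### Step 3. The limiting slices

Choose $k\in\{0,\dots,c-1\}$ with $s_k=o(h)$ and $s_{k+1}\asymp h$. Put $E=E_k$. Let $L_1$ be the lattice generated by $v_{k+2},\dots,v_c$, and let $U$ be its real span. These may be zero.

By (6.5), the generators of $L_1$ have length $\asymp1/h$, so their $\ell^1$-norms are bounded. After relabelling coordinates, we may assume that $H_0=\operatorname{supp}L_1$ and $L_1\subset\mathbb Z^{H_0}$ are the same throughout the sequence. We have $w_i\asymp h$ for $i\in H_0$.

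By (6.4), $E\oplus U$ is a hyperplane in $V$, and the projections onto its two summands are bounded. Let $t$ be an affine function on $\mathcal F+V$ that is constant along $E+U$ and has $t(K)=[0,1]$. Its linear part $t'$ has norm $\asymp1$. Choose $z^0\in K$ with $t(z^0)=0$, and $g\in V$ with $t'(g)=1$ and $|g|=O(1)$.

Call a sequence of points $z\in\mathcal F+V$ *bounded* if $|z-z^0|=O(1)$. For such a sequence,
$$z=z^0+t(z)g+z_U+z_E,\qquad z_U\in U,\quad z_E\in E,\quad |z_U|+|z_E|=O(1).\tag{6.6}$$
In particular $\|z_E\|_1=o(h)$.

Put $\eta_i=\sum_{j\le k}|(f_j)_i|$, so that $\sum\eta_i=o(h)$. Choose positive $\theta\to0$ with $\sum\eta_i=o(\theta h)$. Define
$$J=\{i\notin H_0:\eta_i>\theta w_i\}.$$
Then $\sum_{i\in J}w_i=o(h)$.

For $i\notin H_0\cup J$, equation (6.6) shows that $z_i$ is an affine function of $t(z)$, up to $o(w_i)$. Its range on $K$ is $[0,w_i]$. So these indices split into two sets $N_\uparrow$ and $N_\downarrow$ such that, for bounded $z$,
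$$z_i=w_i\big(t(z)+o(1)\big)\ \ (i\in N_\uparrow),\qquad z_i=w_i\big(1-t(z)+o(1)\big)\ \ (i\in N_\downarrow).\tag{6.7}$$

Let $H=H_0\sqcup\{\uparrow,\downarrow\}$, and define
$$\rho(z)=\tfrac1h\big(z_{H_0},\ z(N_\uparrow),\ z(N_\downarrow)\big)\in\mathbb R^H .$$
We may assume $\rho(z^0)\to\xi^0$ and $\rho(g)\to\zeta^0$. Regard $U$ as a fixed subspace of $\mathbb R^H$. By (6.6), if $z$ is bounded and $t(z)\to\tau$, then every limit of $\rho(z)$ lies in $\xi^0+\tau\zeta^0+U$.

For $0\le\tau\le1$, put
$$\Pi_\tau=(\xi^0+\tau\zeta^0+U)\cap\mathbb R^H_{\ge0},$$
and let $\Sigma_\tau\subset H$ be the union of the supports of its points. Each $\Pi_\tau$ is nonempty, because $t(K)=[0,1]$. Its points have coordinate sum $1$, because $J$ contributes only $o(h)$.

If $0<\tau<1$, convexity shows that $\Sigma_\tau$ contains $\Sigma_{\tau'}$ for every $\tau'\in[0,1]$. It also contains $H_0$, as a limit of $\rho(\bar z)$ shows.

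When $\uparrow$ or $\downarrow$ belongs to some $\Sigma_\tau$, the set $N_\uparrow$ or $N_\downarrow$ is eventually nonempty. We then represent that symbol in $[n]$ by a chosen member of the set.

### Step 4. Noncontractibility forces a missing face

*Claim.* If $p\in\mathcal F$ has maximal support and $t(p)\to\tau$, then $\operatorname{supp}p$ eventually contains $\Sigma_\tau$.

If $\uparrow\in\Sigma_\tau$, then $\tau>0$, and (6.7) applies. The case of $\downarrow$ is symmetric.

Now let $i\in H_0\cap\Sigma_\tau$. Suppose that $p_i=0$ along a subsequence, with $\rho(p)\to\xi\in\Pi_\tau$. Choose $\xi'\in\Pi_\tau$ with $\xi'_i>0$. The vector $\xi'-\xi\in U$ is positive at $i$ and nonnegative wherever $\xi$ vanishes. These are rational conditions, so some fixed $v\in L_1$ satisfies them. The coordinates of $p$ in $H_0$ at which $\xi$ is positive tend to infinity. So eventually $p+v$ lies in $\mathcal F$ and has larger support than $p$. This contradiction proves the claim.

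An element of $\Sigma_0\cap\Sigma_1$ would lie in every $\Sigma_\tau$. By the claim it would eventually lie in every facet of $\Delta$. Hence
$$\Sigma_0\cap\Sigma_1=\emptyset .$$

Choose $i_0\in\Sigma_0$ and $i_1\in\Sigma_1$. Eventually every facet contains $i_0$ or $i_1$. So $\Delta$ is the union of the closed stars of these two vertices. Both stars are cones, so their intersection cannot be a cone. Hence there is a set $G$ with
$$G\cup\{i_0\}\in\Delta,\qquad G\cup\{i_1\}\in\Delta,\qquad G\cup\{i_0,i_1\}\notin\Delta .\tag{6.8}$$

Choose $p,r\in\mathcal F$ with maximal supports containing $G\cup\{i_0\}$ and $G\cup\{i_1\}$ respectively. Then $p_{i_1}=0$ and $r_{i_0}=0$. The claim forces
$$t(p)\to0,\qquad t(r)\to1 .$$

### Step 5. The exchange theorem supplies the face

Consider the polyhedron
$$D=\{\zeta\in\zeta^0+U:\ \zeta_i\le0\text{ on }\Sigma_0,\ \ \zeta_i\ge0\text{ off }\Sigma_0\}.$$
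Since $\Sigma_0\cap\Sigma_1=\emptyset$, any limit of $\rho(r-p)$ lies in $D$ and has $\zeta(H\setminus\Sigma_0)=1$.

The polyhedron $D$ is bounded. Indeed, add a small multiple of a recession vector to a point of $\Pi_0$ with support $\Sigma_0$. The result lies in $\Pi_0$, so the recession vector vanishes off $\Sigma_0$. It is then nonpositive with coordinate sum zero, so it is zero.

Choose a vertex $\zeta$ of $D$ with $\kappa:=\zeta(H\setminus\Sigma_0)\ge1$. Since $\zeta$ is a vertex, there is a set $Z\subset H_0$ such that $\zeta_Z=0$ and the projection $U\to\mathbb R^Z$ is an isomorphism.

Let $B\subset[n]$ consist of the indices at which $\zeta$ is positive, with $\uparrow$ and $\downarrow$ replaced by the whole sets $N_\uparrow$ and $N_\downarrow$. The sets $Z$, $J$ and $B$ are disjoint. For vectors $b\in V$ with $|b|=O(1)$ and $b_Z=0$, equation (6.6) gives
$$\rho(b)=t'(b)\,\zeta+o(1),\qquad b(B)/h=\kappa\,t'(b)+o(1).\tag{6.9}$$

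Let $x\in r+U$ be the point with $x_Z=p_Z$. It is bounded, because $U$ is fixed and $w_i\asymp h$ on $H_0$. We have $x_J=r_J$, and by (6.9),
$$x(B)-p(B)=(\kappa+o(1))h .$$

Fix $\delta>0$ with $\delta+1/(1+\varepsilon)<1$. Start from $z=p$. As long as $z(B)-p(B)<\delta h$, we have $x(B)-z(B)>e$ by (6.1). So we can apply Corollary 3.2 to $z-\mathbf 1_G$ and $x-\mathbf 1_G$, with the sets $Z,J,B$. Repeating this, we reach a point $z\in p+L$ with
$$z_Z=p_Z,\qquad z_J\ge(\mathbf 1_G)_J,\qquad \delta h\le z(B)-p(B)\le\delta h+e .\tag{6.10}$$

This $z$ is bounded. Otherwise assume $|z-p|\to\infty$, and put $b=(z-p)/|z-p|$. Then $b(B)=o(h)$, so (6.9) gives $t'(b)\to0$ and $\rho(b)\to0$. Together with (6.7), this shows that $b_i=o(w_i)$ for $i\notin J$. For $i\in J$ we have $b_i\ge-w_i/|z-p|$. Hence $\bar z+Mb\in K$ for some sequence $M\to\infty$. This is impossible, since $K$ has bounded diameter.

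We may therefore assume $t(z)\to\tau$ and $\rho(z)\to\xi$. By (6.9) and (6.10),
$$\delta\le\kappa\tau\le\delta+\frac1{1+\varepsilon}<1,$$
so $0<\tau<1$. By (6.7), $z$ is eventually positive on $N_\uparrow\cup N_\downarrow$.

Choose $\xi'\in\Pi_\tau$ positive on $H_0$. Then $\xi'-\xi\in U$. Add to $z$ an element of $L_1$ at bounded $\ell^1$-distance from $h(\xi'-\xi)$. This changes only the coordinates in $H_0$, and eventually makes all of them positive.

The resulting point lies in $\mathcal F$. It is positive outside $J$, and by (6.10) it is positive on $G\cap J$. So its support contains $G\cup\{i_0,i_1\}$. This contradicts (6.8) and proves Theorem B. ∎
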